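\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hilb}{\mathscr{H}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

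\title{On the $\phi^4_3$ Hamiltonian and abstract boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the Hamiltonian of weakly coupled $\phi^4$ theory in three space-time dimensions, with neither an ultraviolet nor a volume cutoff, as a self-adjoint operator on Fock space. It generates the evolution from one null plane to the next. Its domain is given explicitly by a boundary condition that relates the sectors with $n$ and $n+2$ particles. We prove that this operator is positive, that it is the limit of mass-renormalised cutoff Hamiltonians, and that it generates a non-Gaussian field satisfying all the Wightman axioms.
\end{abstract}

\section{Introduction}

We consider a relativistic scalar field with a quartic self-interaction. One term of the interaction splits a particle into three. This term is too singular to be an operator on Fock space, and it produces an infinite shift of the mass. We will define the Hamiltonian by absorbing this term into a boundary condition, and then show that the resulting dynamics is local and Poincar\'e invariant.

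Teufel and Tumulka~\cite{TT} proposed such \emph{interior-boundary conditions} as a way to write down the Hamiltonians of quantum field theory without cutoffs. Lampart and Schmidt~\cite{LS} carried this out for nonrelativistic particles that emit bosons, and thereby gave the direct description of the renormalised operator that Nelson~\cite{Ne} had asked for. Their method has been extended to more singular interactions~\cite{La19,La23}, to pseudorelativistic particles~\cite{Sch} and to an abstract setting~\cite{Po}. In these models the number of sources is conserved and there is no Lorentz invariance.

For a relativistic field, Haag's theorem rules out a Hamiltonian on the Fock space of the time-zero fields. In three dimensions a change of representation is needed even with a volume cutoff~\cite{Gl,GJ}; see~\cite{FHV} for recent work on this phenomenon. The Wightman theory of $\phi^4_3$ was constructed by Euclidean methods~\cite{FO,MS}, which give little information on the domain or the action of its Hamiltonian. Recent progress on the Hamiltonian in finite volume can be found in~\cite{BG}.

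Dirac's front form~\cite{Di} avoids Haag's theorem by prescribing the fields on a null plane~\cite{LKS,SS,Dr}. Formally, the interaction then leaves the Fock vacuum invariant. For $\phi^4_3$ the front-form Hamiltonian has been renormalised in perturbation theory~\cite{MPPZ} and studied numerically~\cite{AKKW}. Its nonperturbative status is delicate, because of the modes of zero longitudinal momentum; see e.g.~\cite{FKW}. In the present article we show that it is a self-adjoint operator, on a domain of the type found in~\cite{LS}, and that it defines a Wightman theory. We know of no earlier construction of an interacting Wightman field in more than two dimensions from a Hamiltonian on Fock space.

\subsection{A scalar field on a null plane}

On Minkowski space $\R^{1+2}$ we use the coordinates $t=(x^0+x^1)/2$, $y=(x^0-x^1)/2$ and $z=-x^2$. Then
\[
x\cdot x=4ty-z^2,\qquad p\cdot x=p^-t+p^+y+p^\perp z,\qquad p\cdot p=p^+p^--(p^\perp)^2 .
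\]
A particle has momentum $k=(k^+,k^\perp)\in(0,\infty)\times\R$, and the Hilbert space is the bosonic Fock space
\[
\hilb=\Gamma\big(L^2((0,\infty)\times\R)\big)=\bigoplus_{n\ge0}\hilb^{(n)},
\]
with vacuum $\Omega$. The field on the plane $t=0$ is $\varphi=\varphi_++\varphi_-$, where
\[
\varphi_-(y,z)=\int\frac{\ue^{-\ui(k^+y+k^\perp z)}}{2\pi\sqrt{2k^+}}\,a(k)\,\ud k,\qquad \varphi_+=\varphi_-^* .
\]
We set the mass to one and put $e(k)=1+(k^\perp)^2$ and $\omega(k)=e(k)/k^+$. Besides the number operator $N$ and the momenta $P^+=\ud\Gamma(k^+)$, $P^\perp=\ud\Gamma(k^\perp)$, we need the multiplication operators
\[
L=\ud\Gamma(\omega),\qquad W=\ud\Gamma(1/k^+),\qquad Y=W^{1/3}L^{2/3}.
\]
Here $L$ is the free Hamiltonian, and adding $sW$ shifts the square of the mass by $s$. We have $W\le Y\le L$ and $N^2\le P^+W$. For $R>0$ let $\hilb_R=1_{(0,R]}(P^+)\hilb$. On this space $W\ge 1/R$.

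The potential $\frac{g}{4!}\phi^4$ leads to the formal Hamiltonian
\begin{equation}\label{eq:formal}
L+\frac g{12}\int\wick{\varphi^4}\,\ud y\,\ud z=L+g(A+A^*+V),\qquad A=\frac13\int\varphi_+\varphi_-^3,\quad V=\frac12\int\varphi_+^2\varphi_-^2 .
\end{equation}
The terms $\int\varphi_\pm^4$ vanish, since $P^+$ is conserved and $k^+>0$. The expression~\eqref{eq:formal} does not define a quadratic form that is bounded below, because the second-order energy $-g^2AL^{-1}A^*$ diverges logarithmically.

As a regularisation we restrict $z$ to the lattice $\eps\Z$, $0<\eps\le1$, as in~\cite{BP}. Let $\Pi_\eps$ project onto the space $\hilb_\eps$ of wavefunctions supported where all $|k_j^\perp|\le\pi/\eps$. Define $L_\eps$ with $e_\eps(k)=1+4\eps^{-2}\sin^2(\eps k^\perp/2)$ in place of $e$, and $A_\eps$, $V_\eps$ with $\eps\sum_z$ in place of $\int\ud z$. Let $\sC_\eps$ be the kernel of $(1-\Delta)^{-1}$ on $\R^2\times\eps\Z$, and set $c_\eps=\frac16\int\sC_\eps^3$. This number diverges as $\eps\to0$. The cutoff Hamiltonian is given by the form
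\begin{equation}\label{eq:q}
q_{\eps,g}=L_\eps+g(A_\eps+A_\eps^*+V_\eps)+g^2c_\eps W
\end{equation}
on the finite-particle vectors in $\hilb_\eps\cap D(W^{1/2})$. We will see that this form is positive and closable for small $g$. The operator associated with its closure is denoted by $H_\eps$.

\subsection{A Hamiltonian with abstract boundary conditions}

Following~\cite{LS}, we set $G=-L^{-1}A^*$ and complete the square in~\eqref{eq:q}:
\begin{equation}\label{eq:square}
q_{\eps,g}=(1-gG_\eps^*)L_\eps(1-gG_\eps)+gV_\eps+g^2T_\eps,\qquad T_\eps=c_\eps W-A_\eps L_\eps^{-1}A_\eps^* .
\end{equation}
The operator $T_\eps$ has an explicit limit $T$, given in Equation~\eqref{eq:Tdef}. For $n\ge1$, let $X_\pm$ denote the spaces of $n$-particle functions with finite norm $\norm{\psi}_\pm=\norm{Y^{\pm1/2}\psi}$. We will show that, sector by sector, $G$ maps $D(W^{1/2})$ to $X_+$, while $V$ and $T$ map $X_+$ to its dual $X_-$. All these operators are taken to be zero on $\Omega$.

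\begin{definition}\label{def:adm}
A vector $\psi\in D(W^{1/2})$ is \emph{admissible} if the functions
\begin{equation}\label{eq:IBC}
\zeta^{(n)}:=L\big(\psi^{(n)}-gG\psi^{(n-2)}\big),\qquad n\ge1,
\end{equation}
belong to $X_-$ and their norms are bounded by a polynomial in $n$. In this case we set
\begin{equation}\label{eq:action}
\sH_g\psi=(1-gG^*)\zeta+gV\psi+g^2T\psi .
\end{equation}
\end{definition}

Condition~\eqref{eq:IBC} is the boundary condition. It says that the tail of $\psi^{(n)}$ at large transverse momenta, that is, its singularity where three particles meet, is that of $gG\psi^{(n-2)}$. Our main results are the following. Throughout, $g_0>0$ is a sufficiently small absolute constant.

\begin{thm}\label{thm:main}
Let $0<g\le g_0$. The operator $H=\sH_g$ with domain
\[
D(H)=\big\{\psi\in D(W^{1/2})\ \big|\ 1_{(0,R]}(P^+)\psi\text{ is admissible for all }R,\ \ \sH_g\psi\in\hilb\big\}
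\]
is self-adjoint. It commutes with $P^+$ and $P^\perp$, and $H\Omega=0$ and $H\ge\frac12W$.
\end{thm}

\begin{thm}\label{thm:wightman}
Let $0<g\le g_0$. Then
\[
\phi(t,y,z)=\ue^{\ui tH}\varphi(y,z)\ue^{-\ui tH}
\]
is an operator-valued tempered distribution on $\hilb$ that satisfies the Wightman axioms. It is covariant under a unitary representation of the proper orthochronous Poincar\'e group, whose translations are generated by $(H,P^+,P^\perp)$. It commutes with itself at spacelike separation, and $\Omega$ is cyclic. On $\Omega^\perp$ the energy-momentum spectrum lies in $\{p\cdot p\ge\frac12,\ p^0>0\}$. The truncated four-point function is not zero.
\end{thm}

The boundary condition reproduces the result of mass renormalisation.

\begin{thm}\label{thm:renorm}
Let $0<g\le g_0$. As $\eps\to0$, $(H_\eps\pm\ui)^{-1}\Pi_\eps$ converges strongly to $(H\pm\ui)^{-1}$.
\end{thm}

The question that Nelson posed for his model has the same answer here as in~\cite{LS}.

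\begin{cor}\label{cor:Nelson}
For $0<g\le g_0$ we have $D(H)\cap D(L^{1/2})=\mathbb C\Omega$.
\end{cor}

We will also see that the perturbation series of $\phi$ is the renormalised Feynman series of $\phi^4_3$, with the tadpoles absorbed into the mass. One therefore expects $\phi$ to be unitarily equivalent to the field of~\cite{FO,MS}, after a change of the mass parameter. We do not prove this, and we use no result on the continuum Euclidean model.

In~\cite{LS}, $1-G$ is invertible and $T$ is a small perturbation. Neither argument is available here, since $G$ grows like $N$ and $T$ like $N^2$. These bounds are proved in Section~\ref{sect:ops}, and the exact powers of $N$ are essential. In Section~\ref{sect:pos} we obtain a lower bound on $H_\eps$, uniform in $\eps$, from reflection positivity and the short-distance behaviour of a lattice measure. In Section~\ref{sect:sa} we combine the two to show that solutions of $\sH_g\psi=\xi$ are determined by their perturbation series. This gives Theorems~\ref{thm:main} and~\ref{thm:renorm}. Section~\ref{sect:reg} concerns the regularity of domain vectors. In Section~\ref{sect:wightman} the same uniqueness principle transfers Lorentz invariance from Feynman graphs to the exact theory, and we deduce locality from it.

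\section{The boundary operators}\label{sect:ops}

All estimates of this section are uniform in $\eps\in[0,1]$, where $\eps=0$ denotes the continuum, and we mostly drop the index. For $\eps>0$, transverse momenta are added modulo $2\pi/\eps$. Norms are always defined with the continuum $L$, which is comparable to $L_\eps$ on $\hilb_\eps$. Note that $\omega_\eps$ is subadditive.

For a tuple $K=(k_1,\dots,k_r)$ we write $\bar K=\sum k_i$, $[K]=\prod k_i^+$, $\omega(K)=\sum\omega(k_i)$ and $a(K)=\prod a(k_i)$. Thus
\[
A^*=\frac1{48\pi^2}\int\frac{a^*(K)\,a(\bar K)}{\sqrt{[K]\,\bar K^+}}\,\ud K\qquad(r=3).
\]
All kernels below have a fixed sign, so we may take wavefunctions to be nonnegative when we estimate them. We will use that, for weights $h_i\ge0$ and for $\alpha,\beta\ge0$ with $\alpha+\beta\le1$,
\begin{equation}\label{eq:holder}
\int\prod_ih_i(k_i)\,\norm{a(K)\psi}^2\,\ud K\le\Big\langle\psi,\prod_i\ud\Gamma(h_i)\,\psi\Big\rangle,\qquad
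\ud\Gamma\big((k^+)^{-\alpha}\omega^\beta\big)\le N^{1-\alpha-\beta}W^\alpha L^\beta .
\end{equation}
Moreover, for $r=3$, $b>\frac13$ and $0\le c<b$,
\begin{equation}\label{eq:phase}
\int\delta(p-\bar K)\,\frac{\big(\sum_i1/k_i^+\big)^c}{[K]\prod_i\omega(k_i)^b}\,\ud K\lesssim(p^+)^{3b-1-c}.
\end{equation}
Indeed, the longitudinal integral is a Dirichlet integral, and the transverse one is at most $\norm{e^{-b}}_{3/2}^3$ by Young's inequality.

\subsection{The extended domain}

\begin{lem}\label{lem:G}
For $\frac12<\theta<1$ we have $\norm{W^{(1-\theta)/2}L^{\theta/2}G\psi}\lesssim\norm{NW^{1/2}\psi}$.
\end{lem}

\begin{proof}
Let $c=1-\theta$ and $b=(1+c)/3$, so that $c<b$. For $\psi\in\hilb^{(n)}$ we have to bound $\langle L^{-3b/2}\chi,W^{c/2}A^*\psi\rangle$. After a particle has split into the triple $K$, the value of $W^c$ is at most its previous value plus $(\sum 1/k_i^+)^c$. By the Cauchy--Schwarz inequality and~\eqref{eq:phase}, the square of our expression is bounded by a constant times
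\[
\int\prod_i\omega(k_i)^b\,\norm{a(K)L^{-3b/2}\chi}^2\,\ud K\ \cdot\int\Big((p^+)^c\norm{a(p)W^{c/2}\psi}^2+\norm{a(p)\psi}^2\Big)\frac{\ud p}{p^+}.
\]
By~\eqref{eq:holder} this is $\lesssim n^{2-c}\norm\chi^2\cdot n^c\norm{W^{1/2}\psi}^2$.
\end{proof}

With $\theta=\frac23$ we see that $G:X_+\to X_+$ and $G^*:X_-\to X_-$ have norm $O(n)$. Since $L^{-1}:X_-\to X_+$ is a contraction, the sectors of an admissible vector lie in $X_+$, with polynomially bounded norms.

\subsection{Extending the annihilation operator}

We bring $AL^{-1}A^*$ into normal order. Let $T_j$ be the term in which $j$ of the three created particles are annihilated again. For $j=0,1,2$,
\begin{equation}\label{eq:Tj}
\langle\chi,T_j\psi\rangle=\frac{j!\binom3j^2}{(48\pi^2)^2}\int\frac{\big\langle a(p')a(K)\chi,\big(L+\omega(K)+\omega(K')+\omega(Q)\big)^{-1}a(p)a(K')\psi\big\rangle}{[Q]\sqrt{p^+p'^+[K][K']}}\,\ud K\,\ud K'\,\ud Q .
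\end{equation}
Here $Q$ is a $j$-tuple, $K$ and $K'$ are $(3-j)$-tuples, $p=\bar K+\bar Q$ and $p'=\bar K'+\bar Q$.

The remaining term $T_3$ is diagonal. It multiplies by the sum over the particles $k_l$ of
\[
\frac1{384\pi^4\,k_l^+}\int\frac{\delta(1-\sum x_i)\,\delta(k_l^\perp-\sum q_i^\perp)}{x_1x_2x_3\,\big(\sum_i e(q_i)/x_i+r_l\big)}\,\ud x\,\ud q^\perp,\qquad r_l=k_l^+\sum_{i\ne l}\omega(k_i).
\]
Write the inverse of the last bracket as $\int_0^\infty\ue^{-w(\cdots)}\ud w$ and substitute $\alpha_i=w/x_i$. This gives the Schwinger representation of $\frac16\widehat{\sC_\eps^3}(p_l)/k_l^+$ at the Euclidean momentum $p_l=(\sqrt{r_l},0,k_l^\perp)$. Hence $c_\eps W-T_3$ is multiplication by
\[
T_{\mathrm d}=\sum_l\frac{\Sigma_\eps(p_l)}{k_l^+},\qquad \Sigma_\eps(p)=\frac16\int\sC_\eps(x)^3\,(1-\cos p\cdot x)\,\ud x .
\]
This makes sense also for $\eps=0$, with $\sC_0(x)=\ue^{-|x|}/4\pi|x|$. For all $\eps\geq 0$ we then have, or define,
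\begin{equation}\label{eq:Tdef}
T=T_{\mathrm d}-T_0-T_1-T_2 .
\end{equation}

As $\eps\to0$, $\hat\sC_\eps\to\hat\sC_0$ in $L^{12/7}(\R^3)$ and $\nabla\hat\sC_\eps\to\nabla\hat\sC_0$ in $L^{6/5}(\R^3)$, by dominated convergence. The same holds for higher derivatives. Since $\nabla\Sigma_\eps$ is a multiple of $\nabla\hat\sC_\eps*\hat\sC_\eps*\hat\sC_\eps$, Young's inequality gives
\begin{equation}\label{eq:Sigma}
0\le\Sigma_\eps(p)\lesssim|p|,\qquad|\partial^\beta\Sigma_\eps(p)|\lesssim1\quad(|\beta|\ge1),
\end{equation}
as well as the locally uniform convergence of $\Sigma_\eps$ and its derivatives. Comparing the masses $1$ and $m$ in the same way, we find
\begin{equation}\label{eq:log}
\lim_{\eps\to0}(c_\eps-c_{m\eps})=\frac16\int\frac{\ue^{-3|x|}-\ue^{-3m|x|}}{(4\pi|x|)^3}\,\ud x=\frac{\log m}{96\pi^2}.
\end{equation}

The next lemma uses weighted Schur tests of the kind employed in~\cite{MoSe,LS}.

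\begin{lem}\label{lem:T}
As operators from $X_+$ to $X_-$ on the $n$-th sector, $T_{\mathrm d}$, $V$ and $T_j$ $(j\le2)$ have norms $O(n^{1/2})$, $O(n)$ and $O(n^2)$, respectively.

Suppose that one of the momenta in $K,K',Q$ is restricted to $|k^\perp|>\kappa\ge1$. Then the bound on $T_j$ improves by a factor $\kappa^{-1/12}$. The same holds for $V$ and any of its four momenta, and for $G:X_+\to X_+$ and any of the three created momenta.
\end{lem}

\begin{proof}
We have $|p_l|^2\lesssim k_l^+L$. So $T_{\mathrm d}\lesssim(nWL)^{1/2}\le n^{1/2}Y$ by~\eqref{eq:Sigma} and~\eqref{eq:holder}.

The kernel of $V$ is a multiple of $\delta(\bar K-\bar K')([K][K'])^{-1/2}$, for pairs $K,K'$. Use the Cauchy--Schwarz inequality with the weight $h(k_1)h(k_2)$, where $h=(k^+)^{-1/6}\omega^{1/3}$. We have
\[
\int\frac{\delta(p-\bar K)}{[K]\,h(k_1)h(k_2)}\,\ud K\le\pi\,\norm{e^{-1/3}}_2^2,\qquad \ud\Gamma(h)^2\le nY,
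\]
which is the claim for $V$.

In $T_2$ we bound the resolvent by $(\omega(q_1)\omega(q_2))^{-1/2}$. The integral over $Q$ at fixed $\bar Q$ is then at most $\pi\norm{e^{-1/2}}_2^2$, and what remains is the kernel of $V$.

In $T_1$ we bound the resolvent by $1/\omega(q)$, and apply the Schur test with the weight
\[
h(p,K')=(p^+)^{-1/3}\,\omega(k_1')^{1/3}\,\omega(k_2')^{1/3}.
\]
At fixed $(p,K')$ we have $q=p-\bar K$ and $p'=p+\bar K'-\bar K$, and the integral to be checked is
\[
\int\frac{\ud K}{h(p',K)\,p'^+[K]\,e(q)}\le\int\frac{\ud K}{(p'^+k_1^+k_2^+)^{2/3}\,e(k_1)^{1/3}e(k_2)^{1/3}\,e(q)}\lesssim\norm{e^{-1/3}}_2^2\,\norm{e^{-1}}_1 .
\]
By~\eqref{eq:holder}, the sum of $h$ over all triples of particles is at most $n^2Y$.

In $T_0$, subadditivity shows that the denominator dominates the value of $L$ on the arguments of $\psi$, and on those of $\chi$. We may thus replace the resolvent by a factor $L^{-1/2}$ on each of these vectors. Integrate over $K'$ at fixed $p'$, and over $K$ at fixed $p$, using the Cauchy--Schwarz inequality and~\eqref{eq:phase} with $b=\frac59$. This leaves the factor $(p^+p'^+)^{-1/6}$. A further application of the Cauchy--Schwarz inequality, in $(p,p')$, bounds $T_0$ in terms of
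\[
\int(p^+)^{-1/3}\prod_i\omega(k_i')^{5/9}\,\norm{a(p)a(K')L^{-1/2}\psi}^2\,\ud p\,\ud K'\le n^2\norm\psi_+^2
\]
and the same expression for $\chi$.

Restricting a momentum replaces one of the norms of powers of $e$ above by its tail. The worst case is $\norm{e^{-1/3}1_{|k^\perp|>\kappa}}_2\lesssim\kappa^{-1/6}$, which enters with a square root.
\end{proof}

\begin{lem}\label{lem:conv}
As $\eps\to0$, the operators $L_\eps^{-1}$, $G_\eps$, $V_\eps$, $T_\eps$ and their adjoints, extended by zero outside $\hilb_\eps$, converge strongly to their continuum versions on each sector of $X_\pm$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:T} we may restrict the momenta listed there to $|k^\perp|\le\kappa$. For $3\kappa<\pi/(2\eps)$ no reduction modulo $2\pi/\eps$ occurs. The kernels then converge pointwise and are dominated by multiples of the continuum kernels, so dominated convergence applies. For $T_{\mathrm d}$ use~\eqref{eq:Sigma}.
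\end{proof}

A change of the mass amounts to a change of the coupling. For $m\ge1$, let $U_m$ be the second quantisation of the unitary map $h(k^+,k^\perp)\mapsto m^{1/2}h(k^+,mk^\perp)$, and put
\[
s(m)=m^2-1-\frac{g^2\log m}{96\pi^2}.
\]

\begin{lem}\label{lem:scale}
If $\psi$ is admissible for the coupling $g$, then $U_m\psi$ is admissible for $g/m$, and
\[
U_m\big(\sH_g+s(m)W\big)\psi=m^2\,\sH_{g/m}U_m\psi .
\]
The norms in Definition~\ref{def:adm} change by at most a power of $m$.
\end{lem}

\begin{proof}
Let $s=m^2-1$, $L_s=L+sW$, $G_s=-L_s^{-1}A^*$ and $T_s=T+sG_s^*WG$. Then $L_s(1-gG_s)\psi=\zeta+sW\psi$ and $G^*-G_s^*=sG_s^*WL^{-1}$. It follows that $(\sH_g+sW)\psi$ is given by~\eqref{eq:action} with $L_s,G_s,T_s$ in place of $L,G,T$. Conjugation with $U_m$ fixes $W$ and maps $L_s,G_s,V$ to $m^2L,G/m,mV$. On the lattice it maps $T_{\eps,s}=c_\eps W-A_\eps L_{\eps,s}^{-1}A_\eps^*$ to $T_{m\eps}+(c_\eps-c_{m\eps})W$. Now use Lemma~\ref{lem:conv} and~\eqref{eq:log}.
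\end{proof}

\section{Positivity}\label{sect:pos}

\begin{prop}\label{prop:pos}
For $0<g\le g_0$ and $0<\eps\le1$ we have $q_{\eps,g}\ge\frac12W$.
\end{prop}

For fixed $\eps$ and a finite-particle vector $\chi$, the functional $q_{\eps,g}(\chi,\cdot)$ is continuous on $D(W^{1/2})$, by Section~\ref{sect:ops} and the bound $L\lesssim\eps^{-2}W$. So the proposition implies that $q_{\eps,g}$ is closable.

We will identify the form, with a smaller mass, as the short-distance limit of a positive quantity in a Euclidean model. The mass that appears is the one predicted by Burkardt~\cite{Bu}. We control it with the first skeleton inequality, in the spirit of~\cite{BFS2}.

\subsection{A Euclidean lattice measure}

Fix $\eps$ and an even number $M\ge1/\eps$. Let $\delta=2^{-j}$, let $\ell$ be a large even integer, and consider the torus $(\delta\Z/\ell\Z)^2\times(\eps\Z/M\eps\Z)$. Integrals now stand for Riemann sums. Let $\E$ be the expectation for the nearest-neighbour action
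\[
\int\Big(\frac12|\nabla\phi|^2+\frac b2\phi^2+\frac g{4!}\phi^4\Big),\qquad b\in\R .
\]
Let $S(x-x')=\E[\phi(x)\phi(x')]$, let $U_4$ be the truncated four-point function, and let $\hat p^2$ be the symbol of $-\Delta$. We use the following known inequalities.
\begin{itemize}
\item Griffiths: the moments of $\phi$ are nonnegative and increase with the nearest-neighbour couplings.
\item The Gaussian inequality~\cite{New,BFSp}, valid for arbitrary nonnegative couplings:
$\E[\phi_1\cdots\phi_{2n}]\le\sum_{j\ge2}\E[\phi_1\phi_j]\,\E[\prod_{i\ne1,j}\phi_i]$.
\item The tree bound~\cite{BFS1}: $0\ge U_4(x_1,\dots,x_4)\ge-g\int\prod_iS(x_i-x)\,\ud x$.
\item The infrared bound~\cite{FSS}: $\hat S(p)\le1/\hat p^2$ for $p\ne0$.
\end{itemize}

As $b$ ranges over $\R$, $\int S$ takes every positive value. We choose $b$ so that $\int S=4$, and put $\sigma=b+\frac g2S(0)$. Integration by parts gives $1=4\sigma+\frac g6\int U_4(0,0,0,x)\,\ud x$. Hence
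\[
\frac14\le\sigma\le\frac14+\frac{g^2}6\int S^3 .
\]
Let $\sC=(1-\Delta)^{-1}$ on the torus. Then $0\le\hat S\le\min(4,1/\hat p^2)\le\hat\sC+5\hat\sC^2$, and $\int S^3$ is increasing in $\hat S$. Note that $\norm{\sC_\eps*\sC_\eps}_\infty\le\norm{\sC_\eps}_2^2$ is bounded uniformly in $\eps$. We obtain, with an absolute constant $C$,
\begin{equation}\label{eq:sigma}
\limsup_{M\to\infty}\,\limsup_{\delta\to0}\,\limsup_{\ell\to\infty}\ \sigma\le\frac14+g^2(c_\eps+C)<\frac12+g^2c_\eps .
\end{equation}
This determines $g_0$ for the present section. From now on constants may depend on $\eps$ and $M$.

Relative to the Gaussian expectation $\E_0$ with covariance $\sC$, the interaction is
\[
\mathcal U=\int\Big(\frac\beta2\wick{\phi^2}+\frac g{4!}\wick{\phi^4}\Big),\qquad \sigma=1+\beta+\frac g2\big(S(0)-\sC(0)\big).
\]
Integration by parts and the Cauchy--Schwarz inequality give $\hat S\ge(\hat p^2+\sigma)^{-1}$. So $S(0)-\sC(0)$, and hence $\beta$, is bounded uniformly in $\delta$ and $\ell$.

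\begin{lem}\label{lem:local}
There is $r<\infty$ such that, uniformly in $\delta$ and $\ell$, $\E X\lesssim(\E_0X^{2r})^{1/2r}$ for every $X\ge0$ that depends only on the fields over one unit square $\square$. In particular, for $p<\infty$ and $k\le3$,
\begin{equation}\label{eq:Lp}
\norm{\wick{\phi^k}(h)}_{L^p(\E)}\lesssim\sum_\square\norm h_{L^{8/7}(\square)} .
\end{equation}
\end{lem}

\begin{proof}
Let $X_\square$ be the reflected copies of $X$. The chessboard estimate~\cite{FILS} and Jensen's inequality $\E_0\ue^{-\mathcal U}\ge1$ give
\[
(\E X)^{\ell^2}\le\E\prod_\square X_\square\le\E_0\prod_\square X_\square\,\ue^{-\mathcal U_\square}.
\]
Take smooth cutoffs $\chi_\square$ that equal one on $\square$. They satisfy $\sum\norm{\chi_\square u}_{H^1}^2\le r\norm u_{H^1}^2$. By duality, the joint covariance of the fields over the different squares is at most $r$ times its block-diagonal part. Under this condition, \cite[Thm.~1]{CDP} bounds the Gaussian expectation of a product by the product of the $L^r$-norms. So $\E X\le\norm{X\ue^{-\mathcal U_\square}}_{L^r(\E_0)}$.

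Nelson's estimate, in its lattice form~\cite{GRS}, says that $\norm{\ue^{-\mathcal U_\square}}_{L^{2r}(\E_0)}$ is bounded uniformly in $\delta$ and $\ell$. We apply it to each of the $M$ layers and use H\"older's inequality. Finally, \eqref{eq:Lp} follows from hypercontractivity and $\langle h,\sC^kh\rangle\le\norm{\sC^k}_4\norm h_{8/7}^2$, where $\sC^k$ is the pointwise power.
\end{proof}

\subsection{The spectrum condition}

By the Gaussian inequality, $|\E\prod\phi(f_i)|\lesssim\prod\norm{f_i}_2$. We let $\ell\to\infty$ and then $\delta\to0$, along subsequences on which $\sigma$ and all these moments converge. This defines a translation invariant functional $\E$ on polynomials in the smeared fields over $\R^2\ni(x_0,x_1)$. Let $\tau_x$ be the translations, and let $\vartheta$ be the reflection in $x_0=0$ combined with complex conjugation.

\begin{lem}\label{lem:spec}
Let $\Psi$ be a polynomial with compact support in $\{x_0>|x_1|\}$, and let $F(x)=\E[\vartheta\Psi\cdot\tau_x\Psi]$. Then $-(\partial_0+\ui\partial_1)F(0)\ge0$.
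\end{lem}

\begin{proof}
We first show that $\E$ is reflection positive for both axes and both diagonals. Before taking the limits, switch off the couplings $\phi_u\phi_v$ across the boundary of the square $[-\rho,\rho]^2$. The measure inside then has all four reflection positivities. Turn these couplings on linearly. By the Gaussian and Griffiths inequalities, a fixed moment changes by at most a constant times $\sum_{i,u}S(x_i-u)$. Here $x_i$ are its arguments and $u$ runs over the boundary sites. Since $\int S=4$, this is $O(1/\ell)$ at fixed $\delta$, for some $\rho\in[\ell/8,\ell/4]$. So the limits of the two measures agree.

Reflection positivity for $\vartheta$ gives $F(x)=\int\ue^{-x_0E+\ui x_1P}\,\ud\nu(E,P)$, with a finite measure $\nu\geq0$. Put $u=x_0+x_1$ and $v=x_0-x_1$. The line $u=0$ separates the supports of $\vartheta\Psi$ and $\Psi$. In the Hilbert space associated with this line, translations in $u$ form a self-adjoint contraction semigroup and translations in $v$ are unitary. So $F$ extends holomorphically to $\Re u>0$, with a bound independent of $v>0$. The same holds with $u$ and $v$ exchanged.

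The flat tube theorem of Malgrange and Zerner~\cite{Ep} extends such a separately holomorphic, bounded function to the convex hull, in the variables $\log u$ and $\log v$. Thus $F$ is bounded and holomorphic for $|\arg u|+|\arg v|<\pi/2$. This region contains all complex $x_1$ with $|x_1|<x_0$. Therefore $\int\ue^{-x_0E+\eta P}\,\ud\nu$ is bounded for real $|\eta|<x_0$. This forces $|P|\le E$ on the support of $\nu$, which implies the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pos}}

Identify $\R^2$ with $\mathbb C$, and let $\partial=\frac12(\partial_0-\ui\partial_1)$. Let $\rho$ be a radial mollifier with small support, and put $\rho_\lambda=\lambda^{-2}\rho(\cdot/\lambda)$ and
\[
J(w,z)=\lambda\int\rho_\lambda(x-\lambda w)\,\partial\phi(x,z)\,\ud x .
\]
Then $\vartheta J(w,z)=-J(-\bar w,z)$. We apply Lemma~\ref{lem:spec} to a linear combination $\Psi$ of products $\prod_iJ(w_i,z_i)$. In each product the $w_i$ are distinct points of the open quadrant. The support of $\rho$ is taken smaller than their distances from each other and from the boundary.

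The derivative $\partial_0+\ui\partial_1$ turns one factor $\partial\phi$ into $\frac12(\partial_0^2+\partial_1^2)\phi$. Away from the other factors, integration by parts replaces $(\partial_0^2+\partial_1^2)\phi$ by
\[
\mathcal E=(1+\beta-\Delta_z)\phi+\frac g6\wick{\phi^3}.
\]
Here and below we calculate on the torus and then pass to the limits at fixed $\lambda$. So the quantity in Lemma~\ref{lem:spec} is $\lambda/2$ times a Hermitian form in the coefficients of $\Psi$. The entries of this form are, up to the signs from $\vartheta$,
\begin{equation}\label{eq:entries}
-\sum_{j:\ \Re w_j>0}\E\Big[\mathcal E\big(\rho_\lambda(\cdot-\lambda w_j),z_j\big)\prod_{i\ne j}J(w_i,z_i)\Big].
\end{equation}
The product runs over the factors from both $\Psi$ and $\vartheta\Psi$.

We remove the factors $J=\phi(f)$ one at a time, using
\[
\E[\phi(f)X]=\E[\partial_{\sC f}X]-\E[X\,\partial_{\sC f}\,\mathcal U].
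\]
The last term is negligible as $\lambda\to0$. Indeed, $\sum_\square\norm{\sC f}_{L^{8/7}(\square)}\lesssim\lambda$ and $\norm{\rho_\lambda}_{8/7}\lesssim\lambda^{-1/4}$, and all moments of $J$ are bounded by Lemma~\ref{lem:local}. So this term is $O(\lambda^{3/4})$ by~\eqref{eq:Lp}.

Near the origin, $\sC(x,z)=-\delta_{z0}(4\pi\eps)^{-1}\log|x|^2$ up to a $C^1$ function. The contractions of $J(w_i,z_i)$ with $\phi(\lambda w,z)$ and with $J(w_l,z_l)$ therefore tend to
\begin{equation}\label{eq:contr}
\frac{\delta_{zz_i}}{4\pi\eps\,(w-w_i)}\qquad\text{and}\qquad-\frac{\delta_{z_lz_i}}{4\pi\eps\,(w_l-w_i)^2}.
\end{equation}
These are holomorphic, so averaging with $\rho$ has no effect. What is left of $\mathcal E$ after one contraction has expectation $\sigma-\Delta_z$. After three contractions it is $g$, and after an even number its expectation is zero. The limit of~\eqref{eq:entries} is thus given by Wick's rule with the contractions~\eqref{eq:contr}, and with $\mathcal E$ replaced by
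\begin{equation}\label{eq:Eeff}
(\sigma-\Delta_z)\varphi+\frac g6\wick{\varphi^3}\qquad\text{at }(w_j,z_j).
\end{equation}

Now consider the field $\varphi$ on the null plane, over the same periodic lattice in $z$, and put $y=\ui w$. The contractions of $\partial_w\varphi$ are exactly~\eqref{eq:contr}. Let $\psi$ be the finite-particle vector obtained by substituting $\partial_w\varphi$ for $J$ in $\Psi$, and applying the result to $\Omega$ according to Wick's rule. An uncontracted factor creates a particle at the site $z_i$, with wavefunction proportional to $\sqrt{k^+}\ue^{-k^+w_i}$. We evaluate
\begin{equation}\label{eq:LFform}
\int\ud y\ \eps\sum_z\Big\langle\psi,\Big(\wick{\varphi(\sigma-\Delta_z)\varphi}+\frac g{12}\wick{\varphi^4}\Big)\psi\Big\rangle
\end{equation}
by residues. The integrand is rational in $w$ and $O(|w|^{-2})$, and it has simple poles at the $w_j$. Closing the contour in $\Re w>0$ gives $-2\pi$ times the sum of the residues. By~\eqref{eq:contr}, the pole at $w_j$ contributes minus the insertion~\eqref{eq:Eeff}. So~\eqref{eq:LFform} equals the limit of the Hermitian form with entries~\eqref{eq:entries}, and is nonnegative.

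The functions $\sqrt{k^+}\ue^{-k^+w}$ are total in $L^2((1+1/k^+)\ud k^+)$. So the vectors $\psi$ are dense in every finite sum of sectors of $D(W^{1/2})$. On vectors supported on finitely many sites, the form does not depend on $M$ once $M$ is large. It is increasing in $\sigma$, so by~\eqref{eq:sigma} it is nonnegative on $\eps\Z$ for $\sigma=\frac12+g^2c_\eps$. For this value it equals $q_{\eps,g}-\frac12W$.\qed

\section{Self-adjointness}\label{sect:sa}

In this section we work on the orthogonal complement of $\Omega$.

\subsection{Splitting the boundary condition}

We split off a part of $G$ that is small, as in Glimm's truncated dressing transformation~\cite{Gl}. For a large integer $n_0$, let
\[
\sN=N+n_0,\qquad G_>=1(L>\sN^{48}W)\,G,\qquad G_<=G-G_> .
\]

\begin{lem}\label{lem:split}
Uniformly in $\eps$ and $n_0$,
\[
\norm{G_>\psi}_+\lesssim\norm{\sN^{-6}W^{1/2}\psi},\quad
\norm{L^{1/2}G_<\psi}\lesssim\norm{\sN^2W^{1/2}\psi},\quad
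\norm{LG_<\psi}_-\lesssim\norm{\sN^{17}W^{1/2}\psi},
\]
and $\pm(T+G_<^*LG_<)\lesssim\sN^{1/2}L$.
\end{lem}

\begin{proof}
The first two bounds follow from Lemma~\ref{lem:G} with $\theta=\frac{23}{24}$, and the third from $\theta=\frac23$.

The off-diagonal part of $T+G_<^*LG_<$ is $-(T_0+T_1+T_2)$, restricted to intermediate states with $L>\sN^{48}W$. In this region there are two possibilities. Either $L>\frac12\sN^{48}W$ on the arguments of $\psi$, and then $Y^{1/2}\lesssim\sN^{-8}L^{1/2}$ there. Or one of the three created particles has $|k^\perp|\gtrsim\sN^{24}$. In both cases Lemma~\ref{lem:T} bounds this part by a multiple of $L$.

The diagonal part is $T_{\mathrm d}$ plus the restriction of $T_3$ to $L\le\sN^{48}W$. We bound the characteristic function of this region by $(\sN^{48}W/L)^\alpha$, with $\alpha=\frac1{100}$. Then~\eqref{eq:phase} applies, with $b=(1+\alpha)/3$ and $c\in\{0,\alpha\}$. It gives the bound $\sN^{48\alpha}\sum_l(k_l^+)^{\alpha-1}W^\alpha\le\sN^{49\alpha}W$.
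\end{proof}

For $|\gamma|\le1$ and large $n_0$, the Neumann series defines $E_\gamma=(1-\gamma G_>)^{-1}$. For every fixed $j$,
\begin{equation}\label{eq:E}
\norm{\sN^j(E_\gamma-1)u}_+\lesssim|\gamma|\,\norm{\sN^{j-6}W^{1/2}u},\qquad(1-\gamma G)E_\gamma u=u-\gamma G_<E_\gamma u .
\end{equation}
If $\eps>0$, then $G_>$ vanishes for large $N$, so $E_\gamma$ preserves finite-particle vectors. We define $q_\gamma=q_{\eps,\gamma}$ by~\eqref{eq:square} also for complex $\gamma$. With $\zeta=L(1-\gamma G)\psi$ we have
\begin{gather}
q_\gamma(E_{\bar\gamma}u,\psi)=\langle u,\zeta\rangle-\gamma\langle G_<E_{\bar\gamma}u,\zeta\rangle+\langle E_{\bar\gamma}u,(\gamma V+\gamma^2T)\psi\rangle,\label{eq:test}\\
|q_\gamma(E_{\bar\gamma}u,E_\gamma u)|\lesssim\norm{\sN^2L^{1/2}u}^2 .\label{eq:dressed}
\end{gather}

\begin{lem}\label{lem:apriori}
Let $0<g\le g_0$, and let $H_\eps\psi=\xi$ in the sense of forms. Then, uniformly in $\eps$ and $g$,
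\[
\norm{W^{1/2}\psi}+\norm{N^{-3}\psi}_++\norm{N^{-6}\zeta}_-\lesssim\norm{W^{-1/2}\xi}.
\]
\end{lem}

\begin{proof}
Fix $n_0$. First let $\psi$ be any finite-particle vector in the form domain. Put $\eta=(1-gG)\psi$, $\alpha=\norm{N^{-4}L^{1/2}\eta}$ and $\beta=q_g(\psi,\psi)^{1/2}$. Proposition~\ref{prop:pos} and Lemma~\ref{lem:G} give $\norm{W^{1/2}\psi}+\norm{N^{-1}W^{1/2}\eta}\lesssim\beta$. By H\"older's inequality,
\[
\norm{N^{-3}\eta}_++\norm{N^{-3}\psi}_+\lesssim\alpha^{2/3}\beta^{1/3}+\beta .
\]
Equation~\eqref{eq:test} then yields
\begin{equation}\label{eq:garding}
|\langle u,\zeta\rangle-q_g(E_gu,\psi)|\lesssim\norm{N^6W^{1/2}u}\,\alpha+\norm{N^5u}_+\big(\alpha^{2/3}\beta^{1/3}+\beta\big).
\end{equation}
Take $u=N^{-8}\eta$. Then $\langle u,\zeta\rangle\gtrsim\alpha^2$. Also $|q_g(E_gu,\psi)|\lesssim\alpha\beta$, by~\eqref{eq:dressed} and the Cauchy--Schwarz inequality for the positive form $q_g$. So $\alpha^2\lesssim\alpha\beta+\alpha^{4/3}\beta^{2/3}+\alpha^{2/3}\beta^{4/3}$, that is, $\alpha\lesssim\beta$.

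This bound and~\eqref{eq:garding} extend to the closure of the form. If $H_\eps\psi=\xi$, then $\beta\lesssim\norm{W^{-1/2}\xi}$ and $q_g(E_gu,\psi)=\langle E_gu,\xi\rangle$. Now~\eqref{eq:garding} gives $|\langle u,\zeta\rangle|\lesssim\norm{N^6u}_+\norm{W^{-1/2}\xi}$.
\end{proof}

The lattice equation is the case $\chi=0$, $\gamma=g$ of the system
\begin{equation}\label{eq:sys}
(1-\gamma G)\psi-L^{-1}\zeta=\chi,\qquad(1-\gamma G^*)\zeta+(\gamma V+\gamma^2T)\psi=\xi .
\end{equation}
By Lemma~\ref{lem:conv}, sector-wise weak limits in $X_+\oplus X_-$ of solutions on the lattice solve the continuum system.

For $s\in\mathbb C\setminus(-\infty,-\frac12]$, let $d(s)$ be the distance to the cut. Proposition~\ref{prop:pos} shows that $W^{1/2}(H_\eps+sW)^{-1}W^{1/2}$ is holomorphic in $s$, with norm at most $1/d(s)$. By Montel's theorem we can take a weak limit along a subsequence $\eps\to0$. We obtain holomorphic operators $R(s)$ on each $\hilb_R$, for which $R(s)\xi$ is admissible and
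\begin{equation}\label{eq:R}
(\sH_g+sW)R(s)\xi=\xi,\qquad\norm{W^{1/2}R(s)W^{1/2}}\le1/d(s).
\end{equation}
Moreover, $R(s)\xi$ obeys the bound of Lemma~\ref{lem:apriori}, with an additional factor $1+|s|/d(s)$.

\subsection{Complex coupling}

For complex coupling we have no control at large particle number. We can, however, solve the equation up to $N=g^{-2}$. This is far beyond the number $N\sim g^{-1}$ at which perturbation theory breaks down.

\begin{lem}\label{lem:complex}
Let $g>0$ be small and $n_0=\lceil g^{-2}\rceil$. On the disc $\Re(1/\gamma)>1/(3g)$ there is a holomorphic family of linear maps $(\chi,\xi)\mapsto(\psi,\zeta)$ on the sectors $N\le n_0$ of $X_+\oplus X_-$, with the following properties. Their norms are $O(|\gamma|^{-C})$, and~\eqref{eq:sys} holds in the continuum in the sectors $N\le n_0-2$.
\end{lem}

\begin{proof}
It suffices to construct these maps on the lattice, uniformly in $\eps$, and to take a weak limit. Note that $|\gamma|\le3g$, so $n_0\lesssim|\gamma|^{-2}$. The pair $\psi=E_\gamma\chi$, $\zeta=-\gamma LG_<\psi$ solves the first equation in~\eqref{eq:sys} and is bounded by Lemma~\ref{lem:split}. So we may assume that $\chi=0$.

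For $u',u$ in the sectors $N\le n_0$, let $\mathcal Q_\gamma(u',u)=q_\gamma(E_{\bar\gamma}u',E_\gamma u)$. Expand this form using~\eqref{eq:E} and Lemma~\ref{lem:split}. For $|\gamma|\le4g$ we find
\[
\mathcal Q_\gamma=L+\gamma\mathcal V+\gamma^2(T+G_<^*LG_<)+O(|\gamma|^2)=L+\gamma\mathcal V+O(|\gamma|^2/g),
\]
where $\mathcal V=V-LG_<-G_<^*L$ is symmetric and the errors are forms bounded relative to $L$.

By Proposition~\ref{prop:pos}, $\mathcal Q_{4g}\ge0$. This means that $\mathcal V\ge-(\frac1{4g}+C)L$. On the disc we thus have
\[
\Re\big(\mathcal Q_\gamma/\gamma\big)\ge\Big(\frac1{3g}-\frac1{4g}-C\Big)L\ge L .
\]
By the Lax--Milgram lemma there is a unique $u$ with $\mathcal Q_\gamma(u',u)=\langle E_{\bar\gamma}u',\xi\rangle$ for all $u'$. It is holomorphic in $\gamma$, and $\norm{L^{1/2}u}\lesssim|\gamma|^{-1}\norm\xi_-$.

Put $\psi=E_\gamma u$ and $\zeta=L(1-\gamma G)\psi$. Equations~\eqref{eq:E} and~\eqref{eq:test} bound $\psi$ in $X_+$ and $\zeta$ in $X_-$, for $N\le n_0$. If $v$ lies in the sectors $N\le n_0-2$, then $u'=(1-\bar\gamma G_>)v$ is an allowed test vector. It gives $q_\gamma(v,\psi)=\langle v,\xi\rangle$, which is the second equation in~\eqref{eq:sys}.
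\end{proof}

We will apply this to finite triangular systems
\begin{equation}\label{eq:chain}
\sH_\gamma\psi_i=\xi_i+\sum_{j<i}O_{ij}\psi_j,\qquad i=1,\dots,d .
\end{equation}
Here the $\xi_i\in X_-$ are one-particle vectors, and the $O_{ij}:X_+\to X_-$ are bounded and change $N$ by at most one. Let $\Xi=(\psi_i,\zeta_i)_{i\le d}$, and write each equation in the form~\eqref{eq:sys}. The terms without $\gamma$ form a triangular system with unit diagonal. Inverting it, we obtain
\begin{equation}\label{eq:fix}
\Xi=\Xi_0+(\gamma K_1+\gamma^2K_2)\,\Xi .
\end{equation}
The operators $K_j$ change $N$ by at most $d+2$. By Lemmas~\ref{lem:G} and~\ref{lem:T}, their norms on the $n$-th sector are $O(n^j)$. Iterating~\eqref{eq:fix} defines a formal power series $\sum_k\gamma^k\Xi_k$.

\begin{prop}\label{prop:quasi}
Let $\Xi$ be an admissible solution of~\eqref{eq:chain} for a small $\gamma=g>0$, and let $M=1+\max_{n\le g^{-2}+1}\norm{\Xi^{(n)}}$. Let $\Lambda$ be a linear functional on the sectors $N\le n_1$, with $\Lambda(\Xi_k)=0$ for all $k$. Then
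\[
|\Lambda(\Xi)|\le CM\norm\Lambda\,\exp\Big(-\frac cg\log\frac1g\Big).
\]
The constants $C,c>0$ depend only on $d$, $n_1$ and a bound on the norms of $\xi_i$ and $O_{ij}$.
\end{prop}

\begin{proof}
We first extend $\Xi$ to a holomorphic function $\Xi(\gamma)$ on the disc of Lemma~\ref{lem:complex}. The difference $\Xi(\gamma)-\Xi$ has to solve equations of the form~\eqref{eq:sys}. Their right-hand sides consist of multiples of $\gamma-g$ and of the differences with smaller index $i$. So we can solve them in turn by Lemma~\ref{lem:complex}. We obtain $\Xi(g)=\Xi$ and $\norm{\Xi(\gamma)}\lesssim M|\gamma|^{-C}$, and~\eqref{eq:fix} holds for $N\le n_0-d-2$.

Iterate~\eqref{eq:fix} until every term that contains $\Xi(\gamma)$ is of order $r$ or $r+1$ in $\gamma$. There are at most $2^r$ such terms, and they involve only the sectors $N\le Cr$. The other terms are annihilated by $\Lambda$. If $c$ is small and $r\le c\min(|\gamma|^{-1},g^{-2})$, we get
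\[
|\Lambda(\Xi(\gamma))|\lesssim M\norm\Lambda\,|\gamma|^{-C}(C|\gamma|r)^r\le M\norm\Lambda\,|\gamma|^{-C}\ue^{-r}.
\]
Choose $r$ maximal and put $\mu=1/\gamma$. For suitable $C$, the function $F(\mu)=\Lambda(\Xi(1/\mu))/(CM\norm\Lambda\mu^C)$ is holomorphic on $\Re\mu\ge1/(2g)$ and satisfies $\log|F(\mu)|\le-c\min(|\mu|,g^{-2})$. Poisson's inequality for this half-plane gives
\[
\log|F(1/g)|\le-\frac c{2\pi g}\int_\R\frac{\min(|\nu|,g^{-2})}{(2g)^{-2}+\nu^2}\,\ud\nu\le-\frac{c'}g\log\frac1g .\qedhere
\]
\end{proof}

This is a quantitative form of the uniqueness argument behind Borel summation~\cite{So}. The gain of the logarithm over $\ue^{-c/g}$ is what allows us to use the following fact.

\begin{lem}\label{lem:PL}
Fix $0<g\le g_0$. Let $F$ be holomorphic on $\mathbb C\setminus(-\infty,-\frac12]$, and polynomially bounded on the set where $d(s)\ge1$. If $|F(s(m))|\le\ue^{-cm\log m}$ for large real $m$, then $F=0$.
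\end{lem}

\begin{proof}
For $\Re m\ge2$ we have $\Re s(m)\ge1$ or $|\Im s(m)|\ge1$. So $f(m)=m^{-C}F(s(m))$ is bounded on this half-plane for some $C$. For every $b>0$, the function $f(m)\ue^{b(m-2)}$ is bounded on the real axis and on the line $\Re m=2$. Apply the Phragm\'en--Lindel\"of theorem to the two quadrants, and then to the half-plane. It shows that this function is bounded by $\sup|f|$. Now let $b\to\infty$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:renorm}}

We claim that $\sH_g+s_1W$ is injective on the admissible vectors in $\hilb_R$, for every $s_1$ in the cut plane. Suppose that $\psi$ is in the kernel, and set
\[
\psi(s)=\psi-(s-s_1)R(s)W\psi .
\]
Then $(\sH_g+sW)\psi(s)=0$ by~\eqref{eq:R}. By Lemma~\ref{lem:scale}, $U_m\psi(s(m))$ solves the homogeneous equation with coupling $g/m$. The norms of its sectors are polynomially bounded in $m$ and $n$, and its formal power series is zero.

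Let $v\in\hilb_R$ be a finite-particle vector. Proposition~\ref{prop:quasi} gives $|\langle v,\psi(s(m))\rangle|\le\ue^{-cm\log m}$ for large $m$. By Lemma~\ref{lem:PL}, $\langle v,\psi(s)\rangle$ vanishes identically. Hence $\psi=\psi(s_1)=0$, as claimed.

It follows that $H$ maps $D(H)\cap\hilb_R$ bijectively onto $\hilb_R$, with inverse $R(0)$. This inverse is bounded, symmetric and injective, so $H$ is self-adjoint on $\hilb_R$. The bound $0\le R(0)\le2W^{-1}$ gives $H\ge\frac12W$. The expression $\sH_g$ commutes with bounded functions of $(P^+,P^\perp)$, and these preserve admissibility. So $H$ is the orthogonal sum of its restrictions to $\mathbb C\Omega$ and to the spaces $\hilb_{R+1}\ominus\hilb_R$, $R=0,1,\dots$. This proves Theorem~\ref{thm:main}.

For $\xi\in\hilb_R$, the vectors $(H_\eps\pm\ui)^{-1}\Pi_\eps\xi$ obey the bounds of Lemma~\ref{lem:apriori}. Any weak limit point $\psi$ is therefore admissible and solves $(\sH_g\pm\ui)\psi=\xi$. So the resolvents converge weakly to those of $H$. By the resolvent identity the norms of these vectors converge too, which proves Theorem~\ref{thm:renorm}.\qed

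\begin{rem}\label{rem:copies}
Everything above applies equally to a finite number of independent copies of the field. The momenta then carry an additional discrete label, and the constants depend on the number of copies. The value of $g_0$ does not, since Proposition~\ref{prop:pos} holds for each copy. By Theorem~\ref{thm:renorm}, the resulting operator is the sum of the Hamiltonians of the copies.
\end{rem}

\section{Regularity of domain vectors}\label{sect:reg}

\begin{proof}[Proof of Corollary~\ref{cor:Nelson}]
Let $\psi\in D(H)\cap\hilb_R$ have $\psi^{(n)}\ne0$. We expand $\norm{L^{1/2}G_<\psi^{(n)}}^2$ as in Lemma~\ref{lem:split} and let $n_0\to\infty$. The off-diagonal terms stay bounded, by Lemma~\ref{lem:T}. The diagonal term tends to infinity by monotone convergence, because the integral defining $T_3$ diverges for $\eps=0$. So $G\psi^{(n)}\notin D(L^{1/2})$. On the other hand, $L^{-1}\zeta^{(n+2)}\in D(L^{1/2})$. By~\eqref{eq:IBC}, $\psi^{(n+2)}\notin D(L^{1/2})$.
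\end{proof}

Small powers of $H$ and $L$ are nevertheless comparable. We will need this to prove locality. Let $\mathsf L=1+L+P^+$.

\begin{lem}\label{lem:reg}
We have
\[
\norm{N\psi}+\norm{\mathsf L^{1/12}\psi}\lesssim\norm{(1+H+P^+)^2\psi},\qquad\norm{H^{1/192}\psi}\lesssim\norm{\mathsf L^{1/24}\psi}.
\]
\end{lem}

\begin{proof}
The bound on $N$ follows from $N^2\le2P^+H$. The estimate of Lemma~\ref{lem:apriori} holds for $H$. Together with $W^{-1}\le P^+$, it bounds $\norm{N^{-3}L^{1/3}\psi}$ by $\norm{(P^+)^{2/3}H\psi}$. Now use $L^{1/12}\le N^{-3}L^{1/3}+N$.

For the second inequality, let $u\in\hilb_\eps$ be a unit vector supported where $\mathsf L\le n_0$, and hence $N\le n_0$. By~\eqref{eq:E} and~\eqref{eq:dressed}, $\norm{E_gu-u}\lesssim n_0^{-5}$ and $q_g(E_gu,E_gu)\lesssim n_0^5$. So $\norm{1(H_\eps>n_0^7)u}\lesssim1/n_0$. This passes to the limit by Theorem~\ref{thm:renorm}. We conclude that $\norm{1(H>n_0^7)\psi}\lesssim n_0^{-1/24}\norm{\mathsf L^{1/24}\psi}$. Summing over dyadic $n_0$ proves the claim.
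\end{proof}

\section{The Wightman axioms}\label{sect:wightman}

\subsection{The field}

For $f\in\mathscr S(\R^2)$ and $0<\alpha\le\frac12$, the Cauchy--Schwarz inequality and~\eqref{eq:holder} give
\begin{equation}\label{eq:phi}
\norm{\varphi_-(f)\psi}\lesssim\norm{(k^+)^{\alpha-1/2}\hat f}_2\,\norm{N^{1/2-\alpha}W^\alpha\psi}.
\end{equation}
Taking $\alpha=\frac12$, we see that $\varphi(f)$ is bounded as a form by a multiple of $\norm f_2(H+1)$. So the smeared field $\phi(F)$ is a well-defined form for $F\in\mathscr S(\R^3)$. Its commutators with $H$, $P^+$ and $P^\perp$ are the fields smeared with derivatives of $F$. Commuting powers of these operators through $\phi(F)$ shows that it is a tempered operator-valued distribution on their common smooth vectors, and that it preserves this space.

If $\hat f\in C_c^\infty(\{k^+\ne0\})$, then $\varphi(f)$ is bounded on the spectral subspaces $P^+\le R$. For such test functions, $\varphi(f_1)\cdots\varphi(f_n)\Omega$ is a limit of vectors $\phi(F_1)\cdots\phi(F_n)\Omega$. Hence $\Omega$ is cyclic.

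\subsection{Lorentz covariance}

The Lorentz algebra is generated by the vector fields
\[
Z=z\partial_t+2y\partial_z,\qquad Z'=z\partial_y+2t\partial_z .
\]
We show that $\sum_jZ_j$ and $\sum_jZ_j'$ annihilate the truncated $n$-point function, for every $n\ge2$.

Take $n$ independent copies $\varphi_\rho$ of the field, as in Remark~\ref{rem:copies}, and put $\Phi=\sum_\rho\ue^{2\pi\ui\rho/n}\varphi_\rho$. The vacuum expectation of a product of $n$ such fields is $n$ times the truncated function, and that of a shorter product is zero. For $\hat f_j\in C_c^\infty(\R^2)$ and $w_1>\dots>w_n$, let
\[
\mathcal T(w;f)=\tfrac1n\big\langle\Omega,\Phi(f_1)\,\ue^{-(w_1-w_2)H}\,\Phi(f_2)\cdots\ue^{-(w_{n-1}-w_n)H}\,\Phi(f_n)\Omega\big\rangle .
\]
Define it for the other orderings of the $w_j$ by symmetry. This is the time-ordered truncated function at $t_j=-\ui w_j$. All intermediate vectors lie in a fixed $\hilb_R$. On this space~\eqref{eq:phi}, with $\alpha=\frac14$, gives $\norm{\varphi_-(f)\psi}\lesssim\norm{H^{3/8}\psi}$. Hence
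\[
|\mathcal T(w;f)|\lesssim\prod_j(w_j-w_{j+1})^{-3/4}\,\ue^{-(w_j-w_{j+1})/4R}.
\]
In particular, with $w_n=0$, the function $\mathcal T$ is integrable and its Fourier transform is holomorphic in a strip.

Let $\Delta$ be a moment in $w$ of the distribution $\sum_jZ_j\mathcal T$ or $\sum_jZ_j'\mathcal T$, smeared with $f$. After integration by parts, $\Delta$ is a finite linear combination of expressions
\begin{equation}\label{eq:moment}
\big\langle\Omega,\Phi(h_1)H^{-r_1}\Phi(h_2)\cdots H^{-r_{n-1}}\Phi(h_n)\Omega\big\rangle,\qquad r_j\ge1,
\end{equation}
with $\hat h_j\in C_c^\infty$. So it is a linear functional of the one-particle sector of the solution of a system~\eqref{eq:chain}. In this system each $O_{ij}$ is zero, the identity or some $\Phi(h)$, compressed to $\hilb_R$. In Lemma~\ref{lem:Feynman} we show that the formal power series of $\Delta$ vanishes.

Define $\Delta(s)$ by substituting $R(s)$ for $H^{-1}$ in~\eqref{eq:moment}. This function is holomorphic, and bounded for $d(s)\ge1$. By Lemma~\ref{lem:scale} and the uniqueness of solutions, $U_mR(s(m))U_m^*$ is $m^{-2}$ times the inverse of the Hamiltonian with coupling $g/m$. Moreover, $U_m\varphi(f)U_m^*=\varphi(f_m)$ with $f_m(y,z)=m^{-1/2}f(y,z/m)$. The map $(t,y,z)\mapsto(m^2t,y,mz)$ only rescales $Z$ and $Z'$. So $\Delta(s(m))$ is a power of $m$ times the same moment for the coupling $g/m$ and the test functions $f_{j,m}$.

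The value of $R$ is unchanged by this scaling. We normalise the test functions in~\eqref{eq:moment} in $L^2$, at the cost of a power of $m$. Then Proposition~\ref{prop:quasi} applies with constants independent of $m$, and gives $|\Delta(s(m))|\le\ue^{-cm\log m}$ for large $m$. By Lemma~\ref{lem:PL}, $\Delta=\Delta(0)=0$.

All moments vanish, so $\sum_jZ_j\mathcal T=\sum_jZ_j'\mathcal T=0$. We restrict to $w_1>\dots>w_n$, continue analytically to $\Re(w_j-w_{j+1})>0$ and take boundary values. This shows that the Wightman distributions are Lorentz invariant. As $\Omega$ is cyclic, we obtain the unitary representation of the Poincar\'e group.

On $\Omega^\perp$ the spectrum satisfies $p^+p^-\ge\frac12$, because $2P^+H\ge N^2$. A Lorentz transformation that fixes $p^+$ can make $p^\perp$ vanish, so $p\cdot p\ge\frac12$.

Finally, Lemma~\ref{lem:apriori} and a finite iteration of~\eqref{eq:fix} show that the formal series of~\eqref{eq:moment} is asymptotic as $g\to0$. For $n=4$, the leading term of $\int\mathcal T\,\ud w$ is the graph with one vertex. It is a nonzero multiple of $g$ for suitable $f$. So the truncated four-point function does not vanish if $g_0$ is small.

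\subsection{Locality}

Let $\psi,\psi'$ be vectors generated from $\Omega$ by the smeared fields, and consider the distribution
\[
\mathcal C(x,x')=\langle\psi,[\phi(x),\phi(x')]\psi'\rangle .
\]
We first show that $\partial_{y'}\mathcal C$ can be restricted to a null plane. Let $f,h\in\mathscr S(\R^2)$, and let $\alpha=\frac1{192}$. By~\eqref{eq:phi}, $\varphi(f)$ maps $D(N^{1/2})\cap D(W^{1/2})$ into the dual of $D(H^\alpha)$, since $W^{2\alpha}\le(2H)^{2\alpha}$. The one-particle function of $\varphi(\partial_yh)$ is a multiple of $\sqrt{k^+}\hat h$, so
\[
\norm{\mathsf L^{1/24}\varphi(\partial_yh)\psi}\lesssim\norm{\mathsf L^{1/24}(N+1)^{1/2}\psi}.
\]
By Lemma~\ref{lem:reg}, $\varphi(\partial_yh)$ thus maps smooth vectors continuously into $D(H^\alpha)$. It follows that $\partial_{y'}\mathcal C$ is a continuous function of $(t,t')$, with values in the distributions in the other variables. The same holds jointly in a rotation applied to $\psi$ and $\psi'$. At $t=t'$ the canonical commutation relations show that $\partial_{y'}\mathcal C$ is a multiple of $\delta(y-y')\delta(z-z')$.

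Let $\mathcal R_\theta$ be the spatial rotations, and consider the maps
\[
\Theta_\tau:(\theta,t,y,z,y',z')\mapsto\big(\mathcal R_\theta(t,y,z),\ \mathcal R_\theta(t+\tau,y',z')\big).
\]
Near any point with $z\ne z'$ and for small $\tau$, these are local diffeomorphisms. So the pull-back $\Theta_\tau^*\mathcal C$ depends smoothly on $\tau$. By covariance and the previous paragraph, $\partial_{y'}\Theta_0^*\mathcal C=0$.

Every spacelike vector $\xi=x-x'$ lies in exactly two null planes through the origin. Their null directions $n_\pm(\xi)$ span $\xi^\perp$. We have shown that $n_\pm(\xi)\cdot\partial_{x'}\mathcal C=0$ on the spacelike region. By antisymmetry, $n_\pm(\xi)\cdot\partial_x\mathcal C=0$ as well.

Use $(\xi,x')$ as coordinates. The second pair of equations says that $\mathcal C$ depends on $\xi$ only through $\xi\cdot\xi$, as the spacelike hyperboloids are connected. The first pair then says that $v\cdot\partial_{x'}\mathcal C=0$ for every $v$ orthogonal to some point of the hyperboloid. These vectors span $\R^3$. So $\mathcal C$ is a function of $\xi\cdot\xi$ alone, and hence symmetric in $x$ and $x'$. It is also antisymmetric, so it vanishes at spacelike separation. This completes the proof of Theorem~\ref{thm:wightman}.\qed

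\appendix
\section{Appendix}

The agreement of front-form and covariant perturbation theory, up to tadpoles, is well known in physics~\cite{CM,LB,MPPZ}. We prove the version that we need.

\begin{lem}\label{lem:Feynman}
The formal power series in $g$ of every moment of $\sum_jZ_j\mathcal T$ and of $\sum_jZ_j'\mathcal T$ vanishes.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:conv}, the coefficients of~\eqref{eq:moment} are the limits of those on the lattice. There they are given by the Neumann series for~\eqref{eq:q}, or equivalently by the Dyson series for $\mathcal T$. Wick's rule expresses them as sums over connected graphs. These have $n$ external vertices, four-valent vertices of weight $-g$ and two-valent vertices of weight $-g^2c_\eps$. The internal vertices carry times $w_v$, which are integrated over. A line $l$ with momentum $k_l$ and time difference $\Delta_lw$ contributes
\[
\frac{1(k_l^+\Delta_lw>0)}{2|k_l^+|}\,\exp\Big(-e_\eps(k_l)\,\frac{\Delta_lw}{k_l^+}\Big).
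\]
For $\eps>0$ all integrals converge absolutely, by Section~\ref{sect:ops}.

\emph{Step 1: Schwinger parameters.} Fix the external momenta $p_j^+$ and put $\alpha_l=\Delta_lw/k_l^+$. Then $k^+$ and $w$ are the currents and potentials in the electrical network with resistances $\alpha_l$ and external currents $p_j^+$. So $(k^+,w)\mapsto\alpha$ is a diffeomorphism from the domain of integration onto the set of those $\alpha$ for which no current is zero.

By Kirchhoff's spanning tree formula, the current in $l$ vanishes identically if and only if $l$ lies on no self-avoiding path between two external vertices. Graphs with such a line do not contribute; these are the graphs with tadpoles. For the others, the set of $\alpha$ has full measure for almost all $p^+$. Differentiating $\Delta_lw=\alpha_lk_l^+$ gives
\[
\prod_l|k_l^+|^{-1}\,\ud k^+\,\ud w=U(\alpha)^{-1}\,\ud\alpha ,
\]
where $U$ is the determinant of the network, that is, the first Symanzik polynomial. The external potentials are $w_j=\sum_iR_{ij}(\alpha)p_i^+$, where $R$ is the symmetric resistance matrix.

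Multiply by $\exp(\sum_jp_j^-w_j)$, with $\sum_jp_j^-=0$, viewed as a formal series in $p^-$. The longitudinal part of a graph with $h$ loops becomes
\[
(4\pi)^{-h}\int\frac{\ud\alpha}{U(\alpha)}\,\exp\Big(-\sum_l\alpha_le_\eps(k_l)+\sum_{i,j}R_{ij}\,p_i^+p_j^-\Big).
\]
This is the Taylor series in $(p^1,p^2)$ of the Euclidean Feynman amplitude on $\R^2\times\eps\Z$, under the substitution $p^+=p^1+\ui p^2$, $p^-=-p^1+\ui p^2$.

\emph{Step 2: the limit.} Call two vertices joined by three lines a sunset. Distinct sunsets are disjoint. Exchanging a sunset for a two-valent vertex preserves the absence of tadpoles, and the sum of the two is the insertion $-g^2\Sigma_\eps$. We absorb all these insertions into the lines. A line then carries the factor $\hat\sC_\eps(\Sigma_\eps\hat\sC_\eps)^j$. By~\eqref{eq:Sigma}, this factor and its derivatives are $O((1+|p|)^{-2})$ if $j=0$, and $O((1+|p|)^{-3})$ if $j\ge1$.

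A subgraph with $v$ vertices and $E\ge2$ legs has degree of divergence at most $3-v-E/2$. For a one-particle irreducible subgraph with loops, this is negative unless the subgraph is a sunset or has a line from a vertex to itself. The latter would be a tadpole. Every remaining sunset has a line with $j\ge1$, which lowers its degree to at most $-1$. By Weinberg's theorem~\cite{We}, the integrals of our majorants converge.

These majorants, taken as powers of $1+p^2$, have positive Fourier transforms. So their amplitude, with arbitrary momenta inserted at the vertices, is the Fourier transform of an integrable function. It is bounded and tends to zero at infinity. The terms in which the momentum at some vertex is conserved only up to a nonzero multiple of $2\pi/\eps$ thus vanish in the limit. The others converge by dominated convergence, together with their derivatives in $(p^1,p^2)$. The limit is a smooth function of the external momenta, built from $\hat\sC_0$ and $\Sigma_0$. It is therefore invariant under $O(3)$.

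\emph{Step 3: conclusion.} In the variables $(p^+,p^-,p^\perp)$, this invariance says that the amplitudes are annihilated by
\[
\sum_j\big(p_j^-\partial_{p_j^\perp}+2p_j^\perp\partial_{p_j^+}\big)\qquad\text{and}\qquad\sum_j\big(p_j^+\partial_{p_j^\perp}+2p_j^\perp\partial_{p_j^-}\big).
\]
Up to sign, these are the transforms of $\sum_jZ_j$ and $\sum_jZ_j'$ with the kernel $\ue^{p^-w+\ui p^+y+\ui p^\perp z}$. The Taylor coefficients in $p^-$ are the moments in $w$.
\end{proof}

\end{document}
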